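\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,vmargin=2cm,hmargin=3cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\def\RR{{\mathbb R}}
\def\TT{{\mathbb T}}
\def\p{\partial}
\def\eps{\varepsilon}
\def\PV{\mathrm{P.V.}}
\def\CC{\mathcal C}
\def\DD{\mathcal D}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\jb}[1]{\langle #1\rangle}

\begin{document}
\title[The Muskat problem with corners of arbitrary angle]{Self-similar solutions and the inhomogeneous Muskat problem with corners of arbitrary angle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the interface between two fluids in a porous medium whose permeability may jump across a horizontal line. We prove that every piecewise smooth Lipschitz graph above that line, however steep its sides and however sharp its corners, is the initial datum of a stable solution in which all the corners are rounded at once. Near each corner the solution follows a self-similar solution of the homogeneous Muskat equation, which we construct for every pair of asymptotic slopes. Existence was previously known for obtuse corners, and self-similar solutions for small slopes. The main new tool is a strong maximum principle for the curvature of self-similar profiles, valid at all slopes.
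\end{abstract}
\maketitle
\tableofcontents

\section{Introduction and prior results}

The Muskat problem describes two immiscible fluids that move through a porous medium according to Darcy's law. When the heavier fluid lies below, the equation for the interface is parabolic. It is invariant under the scaling $\lambda^{-1}f(\lambda x,\lambda t)$, which leaves a wedge unchanged. A corner is therefore the simplest singularity of critical strength, and it is a basic question whether the flow can always remove it.

We study this question for the inhomogeneous Muskat problem. Two fluids of equal viscosity, with densities $\rho^+<\rho^-$, lie above and below a periodic graph $y=f(x,t)$. The permeability equals $\kappa^+>0$ above the line $y=-h_2$ and $\kappa^->0$ below it, and $f>-h_2$. We choose the unit of time so that $\kappa^+(\rho^--\rho^+)=2$. The contour equation is then \cite{AG,BCG}
\begin{multline}\label{eq:I}
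\p_t f(x)=\frac1{2\pi}\PV\int_\TT\frac{\sin(\beta)(\p_xf(x)-\p_xf(x-\beta))}{\cosh(f(x)-f(x-\beta))-\cos\beta}\,d\beta\\
+\frac1{4\pi}\int_\TT\frac{\p_xf(x)\sinh(f(x)+h_2)+\sin(x-\beta)}{\cosh(f(x)+h_2)-\cos(x-\beta)}\,\varpi(\beta)\,d\beta,
\end{multline}
where
$$
\varpi(\beta)=\frac1\pi\,\frac{\kappa^+-\kappa^-}{\kappa^++\kappa^-}\int_\TT\frac{\sinh(h_2+f(y))\,\p_xf(y)}{\cosh(h_2+f(y))-\cos(\beta-y)}\,dy .
$$
The right-hand side of \eqref{eq:I} is an $x$-derivative \cite{AG}. The case $\kappa^+=\kappa^-$ is the classical Muskat problem.

At small scales \eqref{eq:I} reduces to the homogeneous equation on the line. We write
$$
\delta_\alpha g(x)=g(x+\alpha)-g(x),\qquad A_\alpha g(x)=\int_0^1g(x+\sigma\alpha)\,d\sigma,
$$
$$
a(p)=\frac1{1+p^2},\qquad \Phi(p,q)=\Re\frac{1+ip}{(1+iq)^2}.
$$
In terms of the slope $g=\p_xf$, the homogeneous equation is
\begin{equation}\label{eq:slope}
\p_tg+v[g]\,\p_xg=\DD[g],
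\end{equation}
with
\begin{equation}\label{eq:vD}
v[g]=\frac1\pi\PV\int_\RR a(A_\alpha g)\frac{d\alpha}\alpha,\qquad
\DD[g]=\frac1\pi\PV\int_\RR\frac{\delta_\alpha g}{\alpha^2}\,\Phi(g,A_\alpha g)\,d\alpha .
\end{equation}

The Lipschitz theory of the homogeneous problem rests on the maximum principle for the slope of C\'ordoba \& Gancedo \cite{CG}. It led to global weak solutions for slopes less than one (Constantin, C\'ordoba, Gancedo \& Strain \cite{CCGS}) and for monotone data (Deng, Lei \& Lin \cite{DLL}). Cameron \cite{Cam} obtained global classical solutions when $(\sup\p_xf_0)(\sup(-\p_xf_0))<1$. Xu, Cameron, Chen, Hu \& Nguyen \cite{XCCHN} localized this condition. Their theorem covers corners whose one-sided slopes satisfy $p_-p_+>-1$, that is, obtuse corners. For large slopes there is no maximum principle, and smooth graphs can turn over \cite{CCFGL}. The local theories for large critical data in $H^{3/2}$ (Alazard \& Nguyen \cite{AN}) and in $C^1$ (Chen, Nguyen \& Xu \cite{CNX}) do not include corners.

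Garc\'ia-Ju\'arez, G\'omez-Serrano, Nguyen \& Pausader \cite{GGNP} constructed self-similar solutions emanating from $p|x|$ for small $p$ (see Na \cite{Na} for small cones in three dimensions). Their numerical results suggest that the corner is rounded for every $p$. Garc\'ia-Ju\'arez, G\'omez-Serrano, Haziot \& Pausader \cite{GGHP} described the evolution of finitely many small corners, and found that asymmetric corners drift by a distance of order $t\log(1/t)$. On the other hand, Agrawal, Patel \& Wu \cite{APW} proved that acute corners persist in the one-phase problem. Thus the two-phase theory stops at the right angle, exactly where the one-phase problem changes its behaviour.

For a discontinuous permeability, local existence and turning were proved by Berselli, C\'ordoba \& Granero-Belinch\'on \cite{BCG}. Global results under size conditions are due to Granero-Belinch\'on \& Shkoller \cite{GS} and Patel \& Shankar \cite{PS}. Alonso-Or\'an \& Granero-Belinch\'on \cite{AG} constructed global weak solutions of \eqref{eq:I} from small Lipschitz data.

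Here we remove all restrictions on the angles and on the slopes of a piecewise smooth datum. To our knowledge the results are new already for $\kappa^+=\kappa^-$.

\subsection{Main results}
We call $G:\RR\to\RR$ a \emph{profile} if $\jb xG'\in H^1(\RR)$ and
\begin{equation}\label{eq:profile}
b\,G'+\DD[G]=0,\qquad b(x)=x-\big(v[G](x)-v[G](0)\big).
\end{equation}
The difference is taken under the integral sign, since $v[G]$ diverges logarithmically at infinity for an asymmetric corner. Thus \eqref{eq:profile} says that $G(x/t)$ solves \eqref{eq:slope} in a frame that moves with the corner. If $G$ is odd, then $v[G]$ converges as a principal value, $v[G](0)=0$, and $G(x/t)$ solves \eqref{eq:slope} itself.

Our first result takes the place of the maximum principle for the slope.

\begin{theorem}\label{teo1}
Let $G$ be a smooth non-constant profile with $G'\geq0$. Then $G'>0$ everywhere.
\end{theorem}

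Our second result provides a self-similar solution for every corner. In particular, it confirms the numerical prediction of \cite{GGNP}.

\begin{theorem}\label{teo2}
For all real numbers $p_-\neq p_+$ there is a strictly monotone profile $G$ with $G(\pm\infty)=p_\pm$. It satisfies $\jb xG'\in H^n(\RR)$ for all $n$, and
\begin{equation}\label{eq:tail}
\lim_{x\to\pm\infty}x^2G'(x)=\frac{p_+-p_-}{\pi(1+p_\mp^2)}.
\end{equation}
If $p_-=-p_+$, then $G$ can be chosen odd.
\end{theorem}

Our last result solves the Cauchy problem for \eqref{eq:I}.

\begin{theorem}\label{teo3}
Let $\kappa^\pm>0$ and let $m\geq3$ be an integer. Let $f_0\in W^{1,\infty}(\TT)$ satisfy $\min f_0>-h_2$. Assume that $\p_xf_0$ has finitely many jumps $x_1,\dots,x_J$ and is Lipschitz on each arc between them. Then there are $T>0$ and
$$
f\in C(\TT\times[0,T])\cap L^\infty(0,T;W^{1,\infty})\cap C((0,T];H^m)
$$
such that $f>-h_2$, $f(\cdot,0)=f_0$, $f$ is a classical solution of \eqref{eq:I} for $t>0$, and $\|\p_x^2f(t)\|_{L^\infty}\leq C/t$.

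Moreover, let $p_{j,\pm}$ be the one-sided slopes at $x_j$ and let $G_j$ be a corresponding profile from Theorem \ref{teo2}. The solution can be chosen so that, for $x$ near $x_j$,
$$
\Big|\p_xf(x,t)-G_j\Big(\frac{x-q_j(t)}t\Big)\Big|\leq C\big(t^{1/4}+|x-x_j|\big),
$$
where
\begin{equation}\label{eq:qj}
q_j(t)=x_j+\frac{a(p_{j,+})-a(p_{j,-})}\pi\,t\log\frac1t+O(t).
\end{equation}
\end{theorem}

We do not prove uniqueness, either of the profiles or of the solution. Theorem \ref{teo3} is local in time, as the turning examples lead one to expect. By rescaling those examples, one also sees that the existence time cannot be expected to depend only on the Lipschitz norm.

\subsection{Notation}
We write $\TT=\RR/2\pi\mathbb Z$ and $\jb x=\sqrt{1+x^2}$. The Hilbert transform is $Hk(x)=\frac1\pi\PV\int\frac{k(y)}{x-y}dy$, and $\Lambda=H\p_x$. The Hardy space of the upper half-plane is $\mathcal H=\{Hk-ik:\ k\in L^2(\RR;\RR)\}$. H\"older norms $C^{n,\gamma}$ include the supremum norms. The positive constants $c$ and $C$ may change from line to line.

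\subsection{Plan of the paper}
In Section 2 we prove Theorem \ref{teo1}. The obstacle is a flat point on a steep side of a narrow wedge, where the opposite side acts with the wrong sign. We exclude it by combining a barrier for the stream function with a logarithmically weighted identity. In Section 3 we prove Theorem \ref{teo2} by continuation from the flat interface. In Section 4 we glue the profiles to the datum and prove Theorem \ref{teo3}. This last argument needs no information on the stability of the profiles.

\section{Strict convexity of the profiles}

We first write \eqref{eq:profile} in complex form. Let $\jb xG'\in H^1$ and let $F$ be a primitive of $G$. Set $z(x)=x+iF(x)$, $\Delta(x,y)=\frac{F(y)-F(x)}{y-x}$, and
\begin{equation}\label{eq:C}
\CC(x)=-\frac1\pi\int_\RR\big[\log|x-y|+\log(1+i\Delta(x,y))\big]\Big(\frac1{z'}\Big)'(y)\,dy .
\end{equation}
An integration by parts shows that $\CC$ is the limit as $R\to\infty$, up to additive constants depending on $R$, of
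\begin{equation}\label{eq:CR}
\frac1\pi\PV\int_{|y-x|<R}\frac{dy}{z(y)-z(x)}=\frac1\pi\PV\int_{|\alpha|<R}\frac{d\alpha}{\alpha(1+iA_\alpha G(x))}.
\end{equation}
Hence
\begin{equation}\label{eq:bD}
b=x-\Re(\CC(x)-\CC(0)),\qquad \DD[G]=-\Im(z'\CC').
\end{equation}
The function $E=\CC-\bar z+b\bar z'$ has constant real part, so $\Im E'=\Im(z'E')=-\DD[G]-bG'$. Therefore $G$ is a profile if and only if
\begin{equation}\label{eq:complex}
\CC=\bar z-b\,\bar z'+\text{constant}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{teo1}]
Suppose that $G'$ vanishes somewhere. We will only use that \eqref{eq:complex} holds for some real function $b$, and this property is invariant under translations and under $x\mapsto-x$. So we may assume that
$$
F(0)=0,\qquad G'(0)=0,\qquad p:=G(0)=\tan\theta\geq0 .
$$
We put $\eps=\pi/2-\theta$ and $s=\sin\eps$. Let $z_0(y)=(1+ip)y$ parametrize the tangent line. Since $G'\geq0$, we have $G''(0)=0$, and so $z(y)-z_0(y)=O(y^4)$.

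\medskip
\textbf{Step 1 (Two identities at the flat point):} On the convex set $\Omega=\{x+iy:\ y>F(x)\}$ define
$$
w(\zeta)=c_0-\frac1\pi\int_\RR\log(z(y)-\zeta)\Big(\frac1{z'}\Big)'(y)\,dy,
$$
where the logarithm is cut along the positive imaginary axis. Up to a constant, $\bar w$ is the velocity of the upper fluid. The function $w$ is holomorphic, smooth up to the boundary, and $O(\log|\zeta|)$ at infinity. Its boundary value is $\CC+i/z'$ plus a constant. Since $i/z'-i=G\,a(G)\,\bar z'$, by \eqref{eq:complex} we can choose $c_0$ so that
\begin{equation}\label{eq:w}
w(z(x))=\bar z(x)-\beta(x)\bar z'(x),\qquad \beta\text{ real}.
\end{equation}
We integrate by parts and use that $\int_\RR(z_0(y)-\zeta)^{-2}dy=0$ for $\zeta\in\Omega$. This gives
\begin{equation}\label{eq:w'}
w'(\zeta)=\frac1\pi\int_\RR\Big[\frac1{(z(y)-\zeta)^2}-\frac1{(z_0(y)-\zeta)^2}\Big]dy .
\end{equation}
By dominated convergence along the imaginary axis, \eqref{eq:w'} and its derivative remain valid at $\zeta=0$.

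Differentiating \eqref{eq:w} we find $\Im(w'(z)z'^2)=\beta G'$, which vanishes at $x=0$ together with its derivative. As $z''(0)=0$, the numbers $e^{2i\theta}w'(0)$ and $e^{3i\theta}w''(0)$ are real.

We use polar coordinates on the two sides of the origin:
$$
z(y)=\rho e^{i(\theta+u)}\quad(y>0),\qquad z(y)=-\rho e^{i(\theta-u)}\quad(y<0).
$$
By convexity, $0\leq u<\eps$ on the right side and $0\leq u<\pi-\eps$ on the left side. For $n=2,3$ let
$$
I_n^\pm=\int_{\pm y>0}\frac{\sin nu}{\rho^n}\,dy .
$$
Since $e^{in\theta}z_0^{-n}$ is real, we have shown that
\begin{equation}\label{eq:two}
I_2^+=I_2^-=:I,\qquad I_3^++I_3^-=0 .
\end{equation}

\medskip
\textbf{Step 2 (The wedge is narrow and steep):} On each side, $D=yG(y)-F(y)$ is non-negative and non-decreasing in $|y|$, and $\rho^2du=D\,d|y|$. The part where $D=0$ has $u=0$ and contributes nothing to $I_n^\pm$. We parametrize the rest by $u$, so that
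$$
I_n^\pm=\int\frac{\sin nu}{\rho^{n-2}}\,\frac{du}D .
$$
Let $h\geq0$ be a non-increasing function of $u$, extended by zero beyond the range of $u$. If $P(0)=0$ and $P'h$ is integrable, Fubini's theorem gives
\begin{equation}\label{eq:abel}
\int P'h\,du=\int P\,d(-h).
\end{equation}
In particular $I=\int\sin^2u\,d(-1/D)$ on each side. At least one side is not straight, so $I>0$, and then neither side is straight.

If $\rho$ is monotone along a side, then \eqref{eq:abel} gives
$$
I_3^\pm=\int\frac{1-\cos3u}3\,d\Big(-\frac1{\rho D}\Big)\geq0 .
$$
On the right side $\rho$ is increasing because $p\geq0$, and the inequality is strict because $u<\pi/2$. Thus $I_3^+>0$ and $I_3^-<0$. So $\rho$ is not monotone on the left side, and
\begin{equation}\label{eq:foot}
\text{there is a point $z_*\neq0$ on the left side whose tangent is orthogonal to $z_*$.}
\end{equation}

On the left side we have $|y|=\rho\sin(u+\eps)$, and we write $d\nu=d(-1/D)$. Let
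$$
P(u)=\sin^2u\,\Big(s+\tfrac12\sin(2u+\eps)\Big).
$$
Direct differentiation shows that
$$
P'(u)=\sin3u\,\sin(u+\eps),\qquad \frac{P(u)}{\sin^2(u+\eps)}=\frac d{du}\,\frac{\sin^3u}{2\sin(u+\eps)} .
$$
We apply \eqref{eq:abel} first with $h=1/(|y|D)$ and then with $h=1/D^2$, and obtain
$$
I_3^-=\int\frac P{|y|}\,d\nu+\int\frac{P}{\sin^2(u+\eps)}\frac{du}{D^2}\geq\int\frac P{|y|}\,d\nu .
$$
We have $P\geq0$ for $u\leq\pi/2$, and $P\geq(s-\frac12)\sin^2u$ always. Since $I_3^-<0$, it follows that $s<1/2$ and that $u$ takes the value $\pi/2$ on the left side, say at $y=-d$. Therefore
\begin{equation}\label{eq:steep}
\eps<\frac\pi6,\qquad p>\sqrt3,\qquad I_3^+=-I_3^-\leq\frac I{2d}.
\end{equation}

\medskip
\textbf{Step 3 (An inequality from the stream function):} We claim that
\begin{equation}\label{eq:Z}
Z:=\int_0^\infty\Im\Big(\frac{e^{2i\theta}}{z^2}\,w(z)\,z'\Big)dy\geq0 .
\end{equation}
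The integrand is $O(y)$ near the origin by \eqref{eq:w}, and $O(y^{-2}\log y)$ at infinity.

Let $W$ be the primitive of $w$ with $W(0)=0$, and let $\psi=\Im W$. By \eqref{eq:w},
$$
d\psi=\Im(\bar z\,dz)=D\,dy\qquad\text{along }\p\Omega .
$$
So $\psi\geq0$ on the right side and $\psi\leq0$ on the left side. We denote by $\vartheta\in(0,\pi)$ the polar angle of $\zeta\in\Omega$ measured from $e^{i\theta}$, and we first show that
\begin{equation}\label{eq:positive}
\{\psi>0\}\subset\{\vartheta<\pi/2\}.
\end{equation}

By \eqref{eq:foot}, $e_*=-iz_*/|z_*|$ is the unit tangent at $z_*$ in the direction of decreasing $y$. Its argument lies in $(\pi/2,\theta+\pi/2)$. Introduce Cartesian coordinates by $\zeta=(X+iY)e_*$. Then $d\psi=X\,dY-Y\,dX$ along $\p\Omega$, and hence
$$
\psi+XY=2\int_0^zX\,dY\qquad\text{on }\p\Omega .
$$
We follow the boundary away from the origin and use convexity. Between $0$ and $z_*$ we have $X\leq0$ and $dY\geq0$. Beyond $z_*$, and on the whole right side, we have $X\geq0$ and $dY\leq0$. Thus $\psi+XY\leq0$ on $\p\Omega$.

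The function $\psi+XY$ is harmonic and $O(|\zeta|^2)$ at infinity. The tangents at $0$ and $z_*$ enclose $\Omega$ in a sector of opening less than $\pi/2$. By the Phragm\'en--Lindel\"of principle, $\psi\leq-XY$ in $\Omega$. So $\psi\leq0$ where $X,Y\geq0$, and in particular on the chord $[0,z_*]$. The maximum principle then gives $\psi\leq0$ in the bounded region $\Omega\cap\{X<0\}$ cut off by this chord. Hence $\psi>0$ only where $X>0>Y$, which proves \eqref{eq:positive}.

Let $\eta$ be smooth and non-decreasing, with $\eta=0$ on $(-\infty,\delta]$ and $\eta=1$ on $[2\delta,\infty)$. The $1$-form $\eta(\psi)\Im(e^{2i\theta}\zeta^{-2}dW)$ vanishes near the origin and on the left side. By \eqref{eq:positive}, its exterior derivative is
$$
\eta'(\psi)\,\frac{\sin2\vartheta}{|\zeta|^2}\,|w|^2\,dA\geq0 .
$$
We apply Stokes' theorem in $\Omega\cap\{|\zeta|<R\}$ and let $R\to\infty$. This proves \eqref{eq:Z} with the extra factor $\eta(\psi)$ in the integrand. The part of the right side where $\psi=0$ lies on the tangent line, and there the integrand of $Z$ vanishes. Letting $\delta\to0$ we obtain \eqref{eq:Z}.

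\medskip
\textbf{Step 4 (Evaluation of $Z$):} Define
$$
N^\pm=\int_{\pm y>0}\frac{\sin2u\,\log\rho-u\cos2u}{\rho^2}\,dy .
$$
We claim that
\begin{equation}\label{eq:mellin}
\pi Z\leq N^--N^+-\pi pI .
\end{equation}
By \eqref{eq:w}, $\Im(e^{2i\theta}w(z)/z)\to0$ as $y\to0$. After an integration by parts, $Z$ is therefore the limit as $\delta\to0$ of $\Im\int e^{2i\theta}w'(\zeta)\,d\zeta/\zeta$, taken over the right side outside the disc $|\zeta|<\delta$. We deform this path into an arc of the circle $|\zeta|=\delta$ followed by the ray from $i\delta$ to $i\infty$. The arc contributes $\Im(i\eps\,e^{2i\theta}w'(0))$ in the limit. On the ray we use \eqref{eq:w'} and
$$
\int_{i\delta}^{i\infty}\frac{d\zeta}{\zeta(z-\zeta)^2}=\frac1{z^2}\Big[\log(\delta+iz)-\frac z{z-i\delta}-\log\delta\Big].
$$
Real constants in the bracket contribute nothing, because $e^{2i\theta}w'(0)$ is real. Dominated convergence now gives
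$$
\pi Z=\Im\int_\RR\big[Q(z(y))-Q(z_0(y))\big]dy,\qquad Q(z)=\frac{e^{2i\theta}}{z^2}\big(\log(iz)+i\eps\big).
$$
The factor $\log(iz)+i\eps$ equals $\log\rho-iu$ on the left side and $\log\rho+iu+i\pi$ on the right side. Hence
$$
\pi Z=N^--N^++\pi\int_0^\infty\Re\big(e^{2i\theta}(z^{-2}-z_0^{-2})\big)\,dy .
$$
Finally, $\int_0^\infty e^{2i\theta}(z^{-2}z'-z_0^{-2}z_0')\,dy=0$, since the integrand is an exact derivative. The real part of this identity shows that the last integral above equals $-\int_0^\infty G\rho^{-2}\sin2u\,dy$, which is at most $-pI$. This proves \eqref{eq:mellin}.

\medskip
\textbf{Step 5 (Conclusion):} On the right side $u<\pi/6$, so $2u\cos2u\leq\sin2u\leq\sin3u$. Jensen's inequality for the probability measure $I^{-1}\rho^{-2}\sin2u\,dy$, together with \eqref{eq:steep}, gives
\begin{equation}\label{eq:N+}
-N^+\leq I\Big(\frac12+\log\frac{I_3^+}I\Big)\leq I\Big(\frac12+\log\frac1{2d}\Big).
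\end{equation}
On the left side we write
$$
\log\rho=\log\frac{|y|}d+\log\frac ds+\log\frac s{\sin(u+\eps)} .
$$
By the choice of $d$ we have $\sin2u\,\log(|y|/d)\leq0$. So \eqref{eq:abel} yields $N^-\leq I\log(d/s)+\int S\,d\nu$, where
\begin{align*}
S(u)&=\int_0^u\Big[\sin2u'\,\log\frac s{\sin(u'+\eps)}-u'\cos2u'\Big]du'\\
&=\sin^2u+\sin(u+\eps)\Big[\sin(u-\eps)\log\frac s{\sin(u+\eps)}-u\cos(u-\eps)\Big].
\end{align*}
If $u\leq\eps$, the last bracket is non-positive, because $\log(\sin(u+\eps)/s)\leq u\cot\eps$ and $\tan(\eps-u)\leq\tan\eps$. If $\eps\leq u<\pi-\eps$, then $s\leq\sin u$ and $0\leq\sin(u-\eps)\leq2\sin u$. Since $x\log(s/x)\leq s/e$, the logarithmic term of $S$ is at most $\sin^2u$. Moreover,
$$
-\sin(u+\eps)\cos(u-\eps)=-\sin u\cos u-s\cos\eps\leq\frac{\sin^2u}{4s\cos\eps}\leq\frac p3\sin^2u,
$$
where we used $\cos^2\eps>3/4$. In both cases $S\leq(2+\pi p/3)\sin^2u$, and so
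\begin{equation}\label{eq:N-}
N^-\leq I\Big(\log\frac ds+2+\frac{\pi p}3\Big).
\end{equation}
We combine \eqref{eq:Z}, \eqref{eq:mellin}, \eqref{eq:N+} and \eqref{eq:N-} and divide by $I$. The length $d$ cancels, and we obtain
$$
\frac{2\pi}3\,p\leq\frac52+\log\frac{\sqrt{1+p^2}}2 .
$$
At $p=\sqrt3$ the left-hand side exceeds $3.6$ and the right-hand side equals $2.5$. The left-hand side also has the larger derivative. This contradicts \eqref{eq:steep}.
\end{proof}

\section{Existence of self-similar solutions}

We follow the classical scheme of global continuation with a nodal property \cite{Rab}. The nodal property is convexity, and Theorem \ref{teo1} prevents it from being lost. (Degree theory has also been used to construct small self-similar capillary water waves \cite{CCGGP}.) We use the Leray--Schauder theorem in the following form \cite[Theorem 3.2]{Rab}.

\smallskip
\emph{Let $X$ be a Banach space, and let $\mathcal T:[0,\infty)\times X\to X$ be continuous and compact, with $\mathcal T(0,\cdot)\equiv k_0$. Then the connected component of $(0,k_0)$ in $\{(\lambda,k):\mathcal T(\lambda,k)=k\}$ is unbounded.}

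\begin{proof}[Proof of Theorem \ref{teo2}]
If $G$ is a profile, so is $-G$. We may therefore assume that $p_-<p_+$. We put $Y^{n,\gamma}=H^n\cap C^{n,\gamma}$ for $n\geq0$ and $0<\gamma<1$. These spaces and $H^1$ are Banach algebras on which $H$ is bounded.

\medskip
\textbf{Step 1 (Two linear facts):} Let $M\in C^\gamma(\RR^2)$ vanish on the diagonal, and set $T_Mk(x)=\frac1\pi\int\frac{M(x,y)}{x-y}k(y)\,dy$. The kernel is bounded by $C\|M\|_{C^\gamma}\min(|x-y|^{\gamma-1},|x-y|^{-1})$. Young's inequality gives, for every $\eta>0$,
\begin{equation}\label{eq:TM}
\|T_Mk\|_{L^2}\leq\|M\|_{C^\gamma}\big(\eta\|k\|_{L^2}+C_\eta\|k\|_{L^1}\big).
\end{equation}
The kernel changes by $O(|h|^\gamma/|x-y|)$ when $x$ moves by $|h|\leq|x-y|/2$. So $T_Mk\in C^{\gamma'}$ for all $\gamma'<\gamma$ if $k\in L^1\cap L^\infty$. If $M\in C^{1,\gamma}$, then $\p_xT_M=T_{M_1}$, where $M_1=\p_xM-M/(x-y)$ belongs to $C^\gamma$ and vanishes on the diagonal. In that case
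\begin{equation}\label{eq:TM1}
\|T_Mk\|_{H^1}\leq C\|M\|_{C^{1,\gamma}}\|k\|_{L^1\cap L^2},\qquad T_M(L^1\cap L^\infty)\subset Y^{1,\gamma'} .
\end{equation}

Next we solve
\begin{equation}\label{eq:carleman}
bk-aHk=h,\qquad\int_\RR k=1,\qquad\jb xk\in L^2,
\end{equation}
by Carleman's method \cite{Mus}. Here $a>0$, $b$ and $h\in L^2$ are given real functions, and we assume that
$$
\ell:=\log\frac{b+ia}{x+i}\in Y^{0,\gamma}.
$$
Since $xHk=H(xk)+\frac1\pi\int k$, the map $k\mapsto V=(x+i)(Hk-ik)$ is a bijection from the real functions satisfying the last two conditions of \eqref{eq:carleman} onto $\frac1\pi+\mathcal H$. The equation becomes $\Im(e^\ell V)=-h$. The function $E=\exp(i\Im\ell-H\Im\ell)$ satisfies $E^{\pm1}-1\in\mathcal H\cap L^\infty$ and has the same argument as $e^\ell$. So the equation is $\Im(EV)=-\tilde h$, where $\tilde h=|E|e^{-\Re\ell}h$. Its unique solution is
\begin{equation}\label{eq:solution}
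k=-\Im\frac{\frac1\pi+H\tilde h-i\tilde h}{(x+i)E}.
\end{equation}
Thus $\|\jb xk\|_{L^2}\leq C(\|\ell\|_{Y^{0,\gamma}})(1+\|h\|_{L^2})$. In each of the algebras $H^1$ and $Y^{n,\gamma}$, the map $(\ell,h)\mapsto\jb xk$ is continuous and bounded on bounded sets.

\medskip
\textbf{Step 2 (The fixed point problem):} Let
$$
X=\{k:\jb xk\in H^1\},\qquad X_0=C^{1/4}\cap L^1\big(\log(2+|x|)\,dx\big).
$$
The embedding $X\subset X_0$ is compact. For $\lambda\geq0$ and $k\in X_0$ we set
$$
G(x)=\frac{p_++p_-}2+\frac\lambda2\int_\RR\operatorname{sgn}(x-y)\,k(y)\,dy,\qquad a=a(G),
$$
and define $z$, $\Delta$, $\CC$ and $b$ as in \eqref{eq:C} and \eqref{eq:bD}. Differentiating \eqref{eq:C} we find
\begin{equation}\label{eq:C'}
\CC'=i\lambda\big(z'^{-2}Hk+T_Mk\big),\qquad M(x,y)=\frac{z'(x)}{z'(y)^2(1+i\Delta(x,y))}-\frac1{z'(x)^2}.
\end{equation}
For $\lambda>0$ the profile equation is therefore
\begin{equation}\label{eq:k}
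bk-aHk=h,\qquad h:=\Re(z'\,T_Mk).
\end{equation}
Let $\mathcal T(\lambda,k)$ be the solution \eqref{eq:solution} of \eqref{eq:carleman} with these $a$, $b$ and $h$. A fixed point with $\lambda=p_+-p_-$ gives a profile with limits $p_\pm$.

The following objects depend continuously on $(\lambda,k)\in[0,\infty)\times X_0$:
\begin{itemize}
\item $M\in C^{1,1/4}$, and hence $h\in H^1$ by \eqref{eq:TM1};
\item $a$ and $(b-x)/\log(2+|x|)$ in $L^\infty$, by \eqref{eq:C};
\item $a'$ and $b'-1$ in $L^2$, by \eqref{eq:C'}.
\end{itemize}
Since $a$ is bounded below, $|b+ia|\geq c\jb x$, and so $\ell\in H^1$ depends continuously on $(\lambda,k)$ too. Hence $\mathcal T$ is continuous from $[0,\infty)\times X_0$ to $X$, and compact on $[0,\infty)\times X$.

For $\lambda=0$ we have $b=x$, $h=0$ and $a$ constant. Then $\mathcal T(0,\cdot)$ is the positive function $k_0=a/(\pi(a^2+x^2))$. Let $\mathcal S$ be the unbounded component given by the Leray--Schauder theorem.

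\medskip
\textbf{Step 3 (Regularity and positivity):} Let $k$ be a fixed point and suppose that $\jb xk\in Y^{n,\gamma}$. This holds for $n=0$ and $\gamma=1/2$. Then $M\in C^{n+1,\gamma}$ and
$$
\p_x^nT_Mk=\sum_{j=0}^n\binom njT_{(\p_x+\p_y)^jM}\,k^{(n-j)} .
$$
By \eqref{eq:TM1}, $h\in Y^{n+1,\gamma'}$. Also $a',b'-1\in Y^{n,\gamma'}$, so $\ell\in Y^{n+1,\gamma'}$. Step 1 gives $\jb xk\in Y^{n+1,\gamma'}$. By induction, $\jb xk\in H^n$ for all $n$.

Now let $(\lambda_n,k_n)\to(\lambda,k)$ be fixed points and let $x_n\to\pm\infty$. Since $H(xk_n)$ converges in $H^1$, we have $x_nHk_n(x_n)\to1/\pi$. The functions
$$
y\mapsto\frac{x_nM_n(x_n,y)}{(x_n-y)\jb y}
$$
are bounded by $C|x_n|\jb{x_n-y}^{-1}\jb y^{-1}$, hence bounded in $L^2$. They converge pointwise, so they converge weakly, while $\jb yk_n$ converges strongly. We multiply \eqref{eq:k} by $x_n$ and obtain
\begin{equation}\label{eq:tailk}
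x_n^2k_n(x_n)\to\frac1\pi\Re\int_\RR\frac{z'(\pm\infty)}{z'(y)^2}\,k(y)\,dy=\frac1\pi\Re\frac1{z'(\mp\infty)}>0 .
\end{equation}

By \eqref{eq:tailk} and uniform convergence, the set $\{(\lambda,k)\in\mathcal S:k>0\}$ is open in $\mathcal S$. It is closed by Theorem \ref{teo1}, since $k_0$ is the only fixed point with $\lambda=0$. Hence $k>0$ on all of $\mathcal S$.

\medskip
\textbf{Step 4 (A uniform H\"older estimate):} Let $(\lambda,k)\in\mathcal S$ with $\lambda\leq p_+-p_-$. From now on the constants depend only on $p_\pm$. Fix $x_0\in\RR$, let $\mu(r)=\int_{|y-x_0|<r}G'$, and let
$$
\mathcal P(r)=\int_\RR\log\Big(1+\frac r{|y-x_0|}\Big)G'(y)\,dy,\qquad r\mathcal P'(r)=\int_\RR\frac{r\,G'(y)}{r+|y-x_0|}\,dy .
$$
We will prove the hole-filling inequality (compare \cite{Wid})
\begin{equation}\label{eq:hole}
\mathcal P(r)\leq C\,r\mathcal P'(r),\qquad 0<r\leq1 .
\end{equation}

For $|x-x_0|\leq2r$ we split $\CC=\CC_1+\CC_2$, where $\CC_1$ is the part $|y-x_0|<4r$ of the integral \eqref{eq:CR}. By convexity,
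$$
N(x):=-\Im(z'\CC_1)=\frac1\pi\int_{|y-x_0|<4r}\frac{F(y)-F(x)-(y-x)G(x)}{|z(y)-z(x)|^2}\,dy\geq0 .
$$
The denominator is comparable to $|y-x|^2$, and
$$
\int_{|y-x|<R}\frac{F(y)-F(x)-(y-x)G(x)}{(y-x)^2}\,dy=\int_{|y-x|<R}\Big(\log\frac R{|y-x|}-1+\frac{|y-x|}R\Big)G'(y)\,dy .
$$
With $R=r$ this shows that $\mathcal P(r)\leq CN(x_0)+Cr\mathcal P'(r)$. With $R=6r$ it shows that the average of $N$ over $|x-x_0|\leq2r$ is at most $C\mu(8r)\leq Cr\mathcal P'(r)$. So there are points $x_1<x_0<x_2$ in this interval at which $N\leq Cr\mathcal P'(r)$.

By \eqref{eq:complex} there is a complex constant $c_1$ such that
$$
N(x)=\Im(c_1z'(x))+\Im\big[z'(x)(\CC_2(x)-\CC_2(x_0))\big]-\Im\big[z'(x)(\bar z(x)-\bar z(x_0))\big].
$$
The last term is $O(r\mu(2r))$. The middle term equals
$$
\frac1\pi\int_{|y-x_0|>4r}\Im\frac{z'(x)(z(x)-z(x_0))}{(z(y)-z(x))(z(y)-z(x_0))}\,dy .
$$
The fraction has modulus $O(r|y-x_0|^{-2})$, and its argument is $O(\mu(|y-x_0|))$ modulo $\pi$. Hence $N=\Im(c_1z')+O(r\mathcal P'(r))$. Since $\Im(c_1z')$ is a monotone function of $x$, the bounds at $x_1$ and $x_2$ imply $N(x_0)\leq Cr\mathcal P'(r)$. This proves \eqref{eq:hole}.

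Since $r\mathcal P'\leq\lambda$, it follows that $\mathcal P(r)\leq Cr^\gamma$ for $r\leq1$, with some $\gamma=\gamma(p_\pm)\in(0,1)$, and that $\mathcal P(r)\leq C\log(2+r)$ for all $r$. These bounds are uniform in $x_0$. They give $\|G\|_{C^\gamma}\leq C$. By \eqref{eq:C} they also give
$$
|\CC(x)-\CC(x')|\leq C\min\big(|x-x'|^\gamma,\ \log(2+|x-x'|)\big).
$$

\medskip
\textbf{Step 5 (Conclusion):} By Step 4, $M$ is bounded in $C^\gamma$ and $\ell$ is bounded in $Y^{0,\gamma}$. Since $\|k\|_{L^1}=1$, Step 1 and \eqref{eq:TM} give
$$
\|\jb xk\|_{L^2}\leq C+\tfrac12\|k\|_{L^2}.
$$
So $k$ is bounded in $L^2$. Then $G$ is bounded in $C^{1/2}$, the functions $a'$ and $b'-1$ are bounded in $L^2$, and $\ell$ is bounded in $H^1$. By \eqref{eq:TM1} and interpolation,
$$
\|k\|_X\leq C(1+\|h\|_{H^1})\leq C(1+\|k\|_{C^{1/4}})\leq C\big(1+\|k\|_X^{3/4}\big).
$$
Thus $\mathcal S\cap\{\lambda\leq p_+-p_-\}$ is bounded. Since $\mathcal S$ is connected and unbounded, it contains a point with $\lambda=p_+-p_-$. This is the required profile, and \eqref{eq:tailk} gives \eqref{eq:tail}.

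If $p_-=-p_+$ and $k$ is even, then $a$ is even while $b$ and $h$ are odd, so $\mathcal T(\lambda,k)$ is even. The same proof in the subspace of even functions produces an odd profile.
\end{proof}

\section{Existence of solutions with corners}

In this section we prove Theorem \ref{teo3} in three stages.
\begin{enumerate}
\item We place a profile at each corner and move it with the flow. The error is a positive power of $t$ in scale-invariant norms.
\item We show that the linearized operator is coercive up to finite rank. This reduces its inversion to a finite system of Volterra equations.
\item We remove the error by a contraction argument.
\end{enumerate}
The logarithmic motion of the corners goes back to \cite{GGHP}. The idea of constructing solutions near a possibly unstable self-similar one, starting from $\log t=-\infty$, is familiar from the work of Jia \& \v Sver\'ak \cite{JS}.

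\begin{proof}[Proof of Theorem \ref{teo3}]
We may assume that $J\geq1$: if there is no corner, we mark any point and use a constant profile. Throughout, $t$ is small and $\ell=\log(1/t)$.

\medskip
\textbf{Step 1 (The equation for the slope):} Fix $r_0<1/2$ such that the corners are more than $8r_0$ apart. Let $\chi\in C_c^\infty(-r_0,r_0)$ be even and equal to $1$ on $[-r_0/2,r_0/2]$. We denote by $v_\chi$ and $\DD_\chi$ the operators \eqref{eq:vD} with the factor $\chi(\alpha)$ inserted, and by $\CC_\chi[g]$ the analogous version of the right-hand side of \eqref{eq:CR}.

Let $g=\p_xf$. The singular part of \eqref{eq:I} is
$$
\frac1\pi\int\chi\,\frac{\delta_\alpha g}\alpha\,a(A_\alpha g)\,d\alpha=-\Im\big((1+ig)\CC_\chi[g]\big)-\frac1\pi\int\chi'(\alpha)\arctan\frac{\delta_\alpha f}\alpha\,d\alpha .
$$
Every other term is an integral in $y$ of a smooth function of $(x-y,f(x),f(y))$, possibly multiplied by $g(x)$ and by $g(y)$. The factor $g(y)$ is removed by an integration by parts. Hence \eqref{eq:I} takes the form
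$$
\p_tf=-\Im\big[(1+ig)(\CC_\chi[g]+U)\big],\qquad U(x)=\int_\TT K(x-y,f(x),f(y))\,dy,
$$
with $K$ smooth on $\TT\times(-h_2,\infty)^2$. Its $x$-derivative is
\begin{equation}\label{eq:g}
\p_tg=\mathcal F(g):=-V[g]\,\p_xg+\DD_\chi[g]-\Im\big((1+ig)\p_xU\big),\qquad V[g]=v_\chi[g]+\Re U .
\end{equation}

We regard \eqref{eq:g} as an equation for an arbitrary periodic function $g$. To define $U$, we let $f$ have the same mean as $f_0$, and derivative equal to $g$ minus its mean. Since $\mathcal F(g)$ is an $x$-derivative, a solution that tends to $\p_xf_0$ in $L^1$ has mean zero. The corresponding $f$ then solves \eqref{eq:I}, because both sides of \eqref{eq:I} have mean zero.

\medskip
\textbf{Step 2 (The approximate solution):} The function
$$
r(x)=\p_xf_0(x)-\sum_j\chi\Big(\frac{x-x_j}4\Big)\,p_{j,\operatorname{sgn}(x-x_j)}
$$
is Lipschitz and vanishes at the corners. Let $r_t$ be its mollification at scale $t$. For $q=(q_1,\dots,q_J)$ near $q^0=(x_1,\dots,x_J)$ we set
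$$
g^q(x,t)=r_t(x)+\sum_j\chi\Big(\frac{x-q_j}4\Big)G_j\Big(\frac{x-q_j}t\Big),
$$
and we define
$$
q_j(t)=x_j+\int_0^tV[g^{q^0}(\cdot,t')](x_j)\,dt',\qquad \bar g=g^{q(t)} .
$$
For $t\leq\pm\alpha\leq r_0$ we have $A_\alpha g^{q^0}(x_j)=p_{j,\pm}+O(|\alpha|+|t/\alpha|^{1/2})$. Hence $\dot q_j=\frac1\pi(a(p_{j,+})-a(p_{j,-}))\ell+O(1)$, which gives \eqref{eq:qj}.

From now on we measure functions in the variable $\xi=x/t$, on the circle of length $2\pi/t$. We write $\|\cdot\|_n$ for the $H^n$ norm and $(\cdot,\cdot)$ for the $L^2$ product there. The operators $\Lambda$, $\delta_\alpha$ and $A_\alpha$ act in $\xi$, and the cutoff becomes $\chi(t\alpha)$. Let
$$
\omega(\xi)=\big(1+\operatorname{dist}(\xi,\{q_j/t\}_j)\big)^{-1}.
$$
Then $t\leq C\omega$ and $\|\omega^{3/4}\|_0\leq C$. By Theorem \ref{teo2},
\begin{equation}\label{eq:gbar}
|\p_\xi^n\bar g|\leq C_n\omega\quad(n\geq1),\qquad|\delta_\alpha\bar g|+|A_\alpha\bar g-\bar g|\leq C\min(1,\omega|\alpha|).
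\end{equation}
We write $\bar V=V[\bar g]$ and $\bar a=a(\bar g)$. The operator $\p_\xi v_\chi$ has the same form as $\DD_\chi$, with $a'(A_\alpha g)$ in place of $\Phi$. So \eqref{eq:gbar} gives $|\bar V|\leq C\ell$ and, for all $n\geq0$,
\begin{equation}\label{eq:coeff}
|\p_\xi^{n+1}\bar V|+|\p_\xi^n\DD_\chi[\bar g]|+|\p_\xi^n\Lambda\bar g|+|\p_\xi^n\Lambda\bar a|\leq C_n\omega^{3/4}.
\end{equation}

We claim that the error $\mathcal E=t\mathcal F(\bar g)-t\p_t\bar g$ satisfies
\begin{equation}\label{eq:error}
\|\mathcal E\|_m\leq Ct^{1/3}.
\end{equation}
By \eqref{eq:gbar}, \eqref{eq:coeff} and $\xi G_j'\in H^n$, we have $\|\mathcal E\|_n\leq C_n\ell$ for every $n$. By interpolation, it suffices to prove that $|\mathcal E|\leq Ct\ell^2$ pointwise, since then $\|\mathcal E\|_0\leq Ct^{1/2}\ell^2$.

At physical distance at least $r_0$ from the corners, each term of $\mathcal E$ is $O(t\ell)$ by \eqref{eq:gbar} and \eqref{eq:tail}. Near the corner $j$ we centre the variable, so that $\xi=(x-q_j)/t$. For $|t\xi|\leq2r_0$ we then have
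$$
\bar g=G_j+r_t,\qquad|r_t|\leq Ct(|\xi|+\ell),\qquad|\p_\xi r_t|+|\p_\xi^2r_t|\leq Ct .
$$
Let $|t\xi|\leq r_0$, and compare the integrals $\DD_\chi[\bar g]$ and $\DD[G_j]$. The region $|\alpha|\leq1$ contributes $O(t\ell)$ to their difference, after pairing $\alpha$ with $-\alpha$. The region $|t\alpha|\geq r_0/2$ contributes $O(t)$. In between, the integrands differ by at most
$$
\frac{Ct}{|\alpha|}+\frac{C\min(1,|\alpha|/\jb\xi)}{\alpha^2}\;t(|\xi|+|\alpha|+\ell)\leq\frac{Ct\ell}{|\alpha|}.
$$
The same comparison applies to $\p_\xi v_\chi$, and $\p_\xi U=O(t)$. If $b_j$ is the function in \eqref{eq:profile} for $G_j$, we obtain
\begin{equation}\label{eq:compare}
\big|\DD_\chi[\bar g]-\DD[G_j]\big|+\big|\p_\xi(\bar V-\xi+b_j)\big|\leq Ct\ell^2 .
\end{equation}
Replacing $q^0$ by $q(t)$ changes $f$ by $O(t\ell)$ uniformly. In the centred variable it changes $r_t$ by $O(t\ell)$ in $C^1$. Hence $|\bar V(0)-\dot q_j|\leq Ct\ell^2$, and so
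\begin{equation}\label{eq:drift}
|\bar V-\dot q_j-\xi+b_j|\leq Ct\ell^2\jb\xi .
\end{equation}
Since $t\p_t\bar g=-(\xi+\dot q_j)G_j'+O(t)$, we conclude that
$$
\mathcal E=b_jG_j'+\DD[G_j]+O(t\ell^2)=O(t\ell^2).
$$
This proves \eqref{eq:error}.

\medskip
\textbf{Step 3 (The equation for the correction):} Since $\Phi(g,g)=a(g)$, we have
$$
t\mathcal F(g)=-V[g]\,\p_\xi g-a(g)\Lambda g+\mathcal B[g],
$$
where
$$
\mathcal B[g]=\frac1\pi\int_\RR\frac{\delta_\alpha g}{\alpha^2}\big[\chi(t\alpha)\Phi(g,A_\alpha g)-\Phi(g,g)\big]d\alpha-\Im\big((1+ig)\p_\xi U\big).
$$
Let $Z^m$ be the space with norm $\|\phi\|_{L^\infty}+\|\p_\xi\phi\|_{m-1}$. It is an algebra and $H^m$ is an ideal in it, with constants independent of $t$.

Put $g=\bar g+\gamma$. We claim that, on the unit ball of $H^{m+1/2}$, the maps
$$
\gamma\mapsto V[g]-\bar V\in Z^m,\qquad\gamma\mapsto a(g)-\bar a\in H^m,\qquad\gamma\mapsto\mathcal B[g]-\mathcal B[\bar g]\in H^m
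$$
have first and second derivatives bounded uniformly in $t$. For $|\alpha|\leq1$, the integrands of $v_\chi$ (after subtracting $a(g)/\alpha$) and of $\mathcal B$ are
$$
\frac{A_\alpha g-g}\alpha\qquad\text{and}\qquad\frac{\delta_\alpha g\,(A_\alpha g-g)}{\alpha^2},
$$
multiplied by smooth functions of $(g,A_\alpha g)$. These are controlled by the Cauchy--Schwarz inequality and the bound
$$
\int_{|\alpha|\leq1}\big(\|\delta_\alpha\phi\|_m^2+\|A_\alpha\phi-\phi\|_m^2\big)\frac{d\alpha}{\alpha^2}\leq C\|\p_\xi\phi\|_{m-1/2}^2 .
$$
For $|\alpha|\geq1$, the weight $\alpha^{-2}$ in $\mathcal B$ is integrable. Each derivative of $v_\chi$ contains a factor $A_\alpha\gamma$, and $\|A_\alpha\gamma\|_{Z^m}\leq C|\alpha|^{-1/2}\|\gamma\|_m$ on the support of the cutoff. Finally, $\gamma$ changes $f$ by $O(t^{1/2}\|\gamma\|_0)$ in $L^\infty$ and by $O(t^{1/2}\|\gamma\|_m)$ in $Z^{m+1}$. So $f$ stays away from $-h_2$, and the derivatives of $\gamma\mapsto U\in Z^{m+1}$ are $O(t^{1/2})$. This proves the claim.

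Let $\tau=\log t$, and let $\p_\tau=t\p_t$ at fixed $x$. Equation \eqref{eq:g} becomes
\begin{equation}\label{eq:gamma}
\p_\tau\gamma+L\gamma=\mathcal E+\mathcal N(\gamma),\qquad L\gamma=\bar V\p_\xi\gamma+\bar a\Lambda\gamma+B\gamma,
\end{equation}
where
$$
B\gamma=(V'[\bar g]\gamma)\,\p_\xi\bar g+a'(\bar g)\,\gamma\,\Lambda\bar g-\mathcal B'[\bar g]\gamma .
$$
By the claim, $\|B\gamma\|_m\leq C\|\gamma\|_{m+1/2}$. Also $\mathcal N(0)=0$, and on the unit ball
\begin{equation}\label{eq:quad}
\|\mathcal N(\gamma_1)-\mathcal N(\gamma_2)\|_m\leq C\sum_{i=1,2}\Big(\|\gamma_i\|_{m+\frac12}\|\gamma_1-\gamma_2\|_{m+1}+\|\gamma_i\|_{m+1}\|\gamma_1-\gamma_2\|_{m+\frac12}\Big).
\end{equation}

We also need that $B$ is concentrated near the corners:
\begin{equation}\label{eq:B}
\|\omega^{-1/4}B\gamma\|_0\leq C\|\gamma\|_{1/2}.
\end{equation}
Splitting at $|\alpha|=1$ shows that $V'[\bar g]\gamma$ has norm at most $C\|\gamma\|_{1/2}$ in $L^2+L^\infty$. So \eqref{eq:gbar} and \eqref{eq:coeff} control the first two terms of $B$. The variation of the term of $\mathcal B$ containing $U$ is bounded pointwise by $Ct(|\gamma|+\|\gamma\|_0)$, which suffices.

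Each remaining term of $\mathcal B'[\bar g]\gamma$ is the integral of $\alpha^{-2}$ times two factors. By \eqref{eq:gbar}, one factor is at most
$$
C\min(1,\omega|\alpha|)\leq C\omega^{1/2}\min(|\alpha|,|\alpha|^{1/2}).
$$
The other is $\delta_\alpha\gamma$ or the variation of the square bracket, and has $L^2$ norm at most $C\min(|\alpha|^{1/2},1)\|\gamma\|_{1/2}$. The integral in $\alpha$ converges, and \eqref{eq:B} follows.

\medskip
\textbf{Step 4 (Coercivity up to finite rank):} We use the identity
$$
(\bar a\Lambda\gamma,\gamma)=\frac1{2\pi}\iint\bar a\,\frac{(\delta_\alpha\gamma)^2}{\alpha^2}\,d\alpha\,d\xi+\frac12(\gamma^2,\Lambda\bar a)
$$
together with \eqref{eq:coeff}, \eqref{eq:B} and Young's inequality. This gives
$$
(L\gamma,\gamma)+\tfrac12\|\gamma\|_0^2\geq2c\|\gamma\|_{1/2}^2-C\|\omega^{1/4}\gamma\|_0^2 .
$$
The weight $\omega$ is small outside fixed $\xi$-neighbourhoods of the corners, and inside them $H^{1/2}$ embeds compactly in $L^2$. So there are finitely many functions $\varphi_1,\dots,\varphi_N$, each of them a fixed $C_c^\infty$ function of one of the centred variables $(x-q_j)/t$, such that
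$$
C\|\omega^{1/4}\gamma\|_0^2\leq c\|\gamma\|_{1/2}^2+\sum_i(\gamma,\varphi_i)^2 .
$$

Let $L_0=L+\sum_i(\cdot,\varphi_i)\varphi_i$, and consider the equation $\p_\tau\gamma+L_0\gamma=h$. Since $\|\gamma\|_0^2=t^{-1}\|\gamma\|^2_{L^2(\TT)}$, its solutions satisfy
\begin{equation}\label{eq:L2}
\frac12\frac d{d\tau}\|\gamma\|_0^2+c\|\gamma\|_{1/2}^2\leq(h,\gamma).
\end{equation}
The usual commutator estimates involve only derivatives of $\bar V$ and $\bar a$, and these are bounded. After interpolation they give
\begin{equation}\label{eq:Hm}
\frac d{d\tau}\|\gamma\|_{m+1/2}^2+c\|\gamma\|_{m+1}^2\leq C\|\gamma\|_0^2+C\|h\|_m^2 .
\end{equation}
By Galerkin's method the equation has a propagator $S(\tau,\tau')$. By \eqref{eq:L2} it is a contraction for $\|\cdot\|_0$.

For $\delta>0$ we define, on the interval $(-\infty,\tau_0)$,
$$
\|\gamma\|_{\mathcal X}=\|e^{-\delta\tau}\gamma\|_{L^\infty H^{m+1/2}\cap L^2H^{m+1}},\qquad\|h\|_{\mathcal Y}=\|e^{-\delta\tau}h\|_{L^2H^m}.
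$$
By \eqref{eq:L2} and \eqref{eq:Hm}, the solution operator $R_0h=\int_{-\infty}^\tau S(\tau,\tau')h(\tau')\,d\tau'$ is bounded from $\mathcal Y$ to $\mathcal X$, uniformly for all sufficiently negative $\tau_0$.

\medskip
\textbf{Step 5 (A right inverse for the linearized equation):} The function $\gamma=R_0(h+\sum_ic_i\varphi_i)$ solves $\p_\tau\gamma+L\gamma=h$ provided that $c_i=(\gamma,\varphi_i)$. This is the Volterra system
\begin{equation}\label{eq:volterra}
c_i(\tau)-\sum_l\int_{-\infty}^\tau\mathcal G_{il}(\tau,\tau')\,c_l(\tau')\,d\tau'=(R_0h,\varphi_i),
\end{equation}
with the bounded kernel $\mathcal G_{il}(\tau,\tau')=(S(\tau,\tau')\varphi_l,\varphi_i)$.

We claim that, for each $\sigma\geq0$, $\mathcal G(\tau+\sigma,\tau)$ has a limit $\mathcal G_\infty(\sigma)$ as $\tau\to-\infty$. To see this, we view $S(\tau+\sigma,\tau)\varphi_l$ in the variable centred at the corner $j$. In this variable the drift is $\bar V-\dot q_j-\xi$, which tends to $-b_j$ locally uniformly by \eqref{eq:drift}. Also $\bar g\to G_j$ locally with all derivatives.

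By \eqref{eq:L2} and \eqref{eq:Hm} these solutions are bounded in $H^{m+1/2}$, so along subsequences they converge locally in $C_\sigma C^2_\xi$. The tails $|\alpha|\geq R$ of the integrals in $\Lambda$ and $B$ are uniformly small, and the terms of $B$ containing $U$ tend to zero. Every limit therefore lies in $L^\infty_\sigma H^m(\RR)$ and solves the autonomous equation
$$
\p_\sigma\gamma-b_j\p_\xi\gamma+a(G_j)\Lambda\gamma+B_j\gamma+\sum_i(\gamma,\varphi_i)\varphi_i=0 .
$$
Here $B_j$ is $B$ with $\bar g=G_j$, $\chi=1$ and $U=0$, and the sum runs over the $\varphi_i$ attached to the corner $j$. The initial value is $\varphi_l$ if $\varphi_l$ is attached to this corner, and zero otherwise. Since $b_j$ is Lipschitz and $B_j$ maps $H^{1/2}$ to $L^2$, the $L^2$ energy estimate shows that this problem has at most one such solution. The claim follows.

The Laplace transform $\widehat{\mathcal G}_\infty(\zeta)$ is holomorphic for $\Re\zeta>0$, and it tends to zero as $|\zeta|\to\infty$ in $\Re\zeta\geq1/4$. So $\det(\mathrm{Id}-\widehat{\mathcal G}_\infty)$ has finitely many zeros in that half-plane. We fix $\delta\in(1/4,1/3)$ such that none of them has real part $\delta$.

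By Plancherel's theorem, $\mathrm{Id}-\mathcal G_\infty*$ is invertible on $e^{\delta\tau}L^2(\RR)$. The kernel $\mathcal G_\infty$ is supported in $\sigma\geq0$. Hence extension by zero, inversion and restriction give a right inverse on $e^{\delta\tau}L^2(-\infty,\tau_0)$, with norm bounded independently of $\tau_0$. On this space, the integral operator in \eqref{eq:volterra} differs from $\mathcal G_\infty*$ by an operator of norm at most
$$
\int_0^\infty e^{-\delta\sigma}\sup_{\tau\leq\tau_0}|\mathcal G(\tau,\tau-\sigma)-\mathcal G_\infty(\sigma)|\,d\sigma .
$$
This tends to zero as $\tau_0\to-\infty$, so \eqref{eq:volterra} can be solved by a Neumann series. We obtain a linear right inverse $R:\mathcal Y\to\mathcal X$ of $\p_\tau+L$, bounded uniformly for all sufficiently negative $\tau_0$.

\medskip
\textbf{Step 6 (Conclusion):} By \eqref{eq:error} and \eqref{eq:quad}, for $\gamma_1,\gamma_2$ in the unit ball of $\mathcal X$,
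$$
\|\mathcal E\|_{\mathcal Y}\leq Ce^{(1/3-\delta)\tau_0},\qquad\|\mathcal N(\gamma_1)-\mathcal N(\gamma_2)\|_{\mathcal Y}\leq C\big(\|\gamma_1\|_{\mathcal X}+\|\gamma_2\|_{\mathcal X}\big)\|\gamma_1-\gamma_2\|_{\mathcal X}.
$$
If $T=e^{\tau_0}$ is small, then $\gamma\mapsto R(\mathcal E+\mathcal N(\gamma))$ is a contraction on a small ball of $\mathcal X$. Its fixed point solves \eqref{eq:gamma}. For $t>0$ it is continuous in time with values in $H^{m+1/2}(\TT)$, since locally in time $\gamma\in L^2H^{m+1}$ and $\p_t\gamma\in L^2H^m$. Moreover,
$$
\|\gamma(t)\|_{L^\infty}+t\|\p_x\gamma(t)\|_{L^\infty}\leq C\|\gamma(t)\|_{m+1/2}\leq Ct^{1/4}.
$$
Thus $g=\bar g+\gamma$ is a bounded solution of \eqref{eq:g}, and it tends to $\p_xf_0$ in $L^1$ as $t\to0$. By Step 1, the corresponding $f$ solves \eqref{eq:I} and tends to $f_0$ uniformly. The remaining assertions follow from the definition of $\bar g$ and \eqref{eq:gbar}.
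\end{proof}

\end{document}
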